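\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\diff}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\eu}{\mathfrak e}
\newcommand{\Mo}{\mathsf M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Zoll families of constant mean curvature spheres]{Zoll families of constant mean curvature spheres\\ on every closed manifold:\\ a Nash--Moser construction}
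\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed manifold of dimension at least three carries a smooth Riemannian metric with a \emph{Zoll family} of spheres of \emph{constant} mean curvature: exactly one sphere of the family is tangent to each co-oriented hyperplane. These metrics are $C^0$-dense among all metrics. They are the higher-dimensional counterparts of Zoll magnetic systems with constant magnetic function. It follows that Hopf's uniqueness theorem holds, for a suitable metric, on every closed three-manifold. We obtain the metrics by solving $S(g)=\mathrm{const}$, where $S$ is a reduced action functional. At a flat metric $\diff S$ is a Bessel multiplier with infinitely many zeros, and no magnetic function is available to compensate for them. We restore right-invertibility by adding small transverse traceless waves to the metric. They make the spheres non-umbilic, and thereby separate the two Fourier integral operators of which $\diff S$ is the sum.
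\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

Let $(M,g)$ be a Riemannian manifold of dimension $n$ and let $f\colon M\to\R$ be smooth. A co-oriented hypersurface $\Sigma\subset M$ has \emph{prescribed mean curvature} $f$ if
\begin{equation}\label{pmc}
H_\Sigma=f|_\Sigma\,,
\end{equation}
where $H_\Sigma$ is the sum of the principal curvatures, equal to $n-1$ for the Euclidean unit sphere with its outward normal. For $n=2$ this is, up to a sign, the equation of the magnetic geodesics of the pair $(g,f)$. The notion of a Zoll magnetic system therefore extends to all dimensions as follows.

\begin{dfn}{\bf (Zoll family)}
A \emph{Zoll family} for $(g,f)$ is a smooth family $\{\Sigma_y\}$ of co-oriented immersed $(n-1)$-spheres solving \eqref{pmc}, parametrized by a closed manifold, whose Gauss map $(y,x)\mapsto(x,T_x\Sigma_y)$ is a diffeomorphism onto the bundle of co-oriented tangent hyperplanes of $M$.
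\end{dfn}

For $f=0$ and $n=2$ one recovers Zoll metrics, whose deformation theory at the round sphere is due to Guillemin \cite{Gui}. Ambrozio, Marques and Neves \cite{AMN} extended his theorem to minimal hypersurfaces in spheres of all dimensions. See also \cite{Gua} for projective spaces and \cite{Mar} for topological rigidity in the minimal case. For $f\neq0$ and $n=2$, the first non-trivial examples were found by Asselle and Benedetti \cite{AB}. Asselle, Benedetti and Berti \cite{ABB} then constructed an infinite-dimensional family on the two-torus, and Bohr and Paternain \cite{BP} obtained examples in every genus. In these three works the function $f$ is one of the unknowns.

The most classical case of \eqref{pmc} is that of a positive \emph{constant} $f=H$. In dimension three, Zoll families are then the transitive families of G\'alvez and Mira \cite{GM}, who showed that such a family contains every immersed sphere of mean curvature $H$. This explains Hopf's theorem \cite{Hopf}, and is closely related to its extensions to homogeneous spaces \cite{AR,MMPR}. The question is which spaces have such a family. We are aware of the following results:
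\begin{enumerate}
\item in space forms and other homogeneous spaces, a family is obtained by moving a single sphere with the isometry group;
\item metrics on spheres with such families have recently been studied by Junior and Miranda \cite{JM}, who prove rigidity results and also record the relation with magnetic systems.
\end{enumerate}
To our knowledge, no example was known on a manifold which has no locally homogeneous metric. In a general metric, small round spheres of constant mean curvature are found only near critical points of the scalar curvature \cite{Ye,PX}.

{\bf Main result.} We show that in dimension at least three there is no topological obstruction, and no obstruction in the $C^0$-geometry either.

\begin{thm}\label{main}{\bf (Zoll families of constant mean curvature)}
Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $n\geq3$. There are $H_0,C>0$ such that, for every $H\geq H_0$, there exists a smooth metric $g$ on $M$ with
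\[
\|g-g_0\|_{C^0}\leq CH^{-1/3}
\]
which has a Zoll family $\{\Sigma_y\}_{y\in M}$ of embedded spheres of constant mean curvature $H$. Each $\Sigma_y$ bounds a ball containing $y$.
\end{thm}

\begin{cor}\label{hopf}{\bf (Hopf's theorem on every three-manifold)}
If $n=3$, every immersed sphere of constant mean curvature $H$ in $(M,g)$ is one of the spheres $\Sigma_y$. In particular, every closed connected three-manifold $M$ has a metric in which all immersed spheres of mean curvature one are embedded and form a smooth family parametrized by $M$ itself.
\end{cor}

Some comments are in order.
\begin{enumerate}
\item {\bf (No model solution)} The constructions in \cite{Gui,AMN,ABB} perturb a known Zoll family. Here $g_0$ is arbitrary, and $M$ need not carry any locally homogeneous metric.
\item {\bf (The $C^0$-topology)} The metrics $g$ oscillate at the scale $1/H$. By \cite{Ye,PX}, if the metrics converged smoothly, small round spheres could form Zoll families only when $g_0$ has constant scalar curvature.
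\item {\bf (The dimension)} The proof uses transverse traceless tensors, which have no analogue on surfaces. We make no claim for $n=2$.
\end{enumerate}

{\bf The action functional $S$.} We set
\begin{equation}\label{scales}
\eps:=\frac{n-1}{H}\,,\qquad \delta:=\eps^{1/3}\,,\qquad G:=\eps^{-2}g_0\,,
\end{equation}
and look for a metric $g$ close to $G$ with a Zoll family of mean curvature $n-1$. A Lyapunov--Schmidt reduction attaches to each $y\in M$ a perturbation $\Sigma_y=\partial\Omega_y$ of the unit sphere centered at $y$. The function
\[
S(g)(y):=\mathrm{Area}_g(\Sigma_y)-(n-1)\mathrm{Vol}_g(\Omega_y)
\]
plays the role of the action in \cite{ABB}: if $S(g)$ is constant, the $\Sigma_y$ form the required Zoll family (Lemma \ref{zollcrit}).

{\bf The Nash--Moser scheme.} At the Euclidean metric, $\diff S$ kills transverse traceless tensors, and acts on conformal variations as a Fourier multiplier proportional to $|\xi|^{1-n/2}J_{n/2+1}(|\xi|)$. Its range misses all frequencies at which this function vanishes. In \cite{ABB} a second Bessel function, without zeros in common with the first, is supplied by the variation of $f$. Since our $f$ is fixed, we have to find a substitute.

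We shall construct a sum $h$ of transverse traceless waves such that $G+\delta h$ solves the equation, after a correction of size $\delta^2$, up to an error $O(\delta^3)$. The following estimate shows that this is accurate enough for Newton's method. We denote by $|\cdot|_j$ the $C^j$-norm of $(M,G)$.

\begin{thm}\label{ri}{\bf (Right inverse of $\diff S$)}
There are integers $r,d\geq10$ and $c_*,\delta_*>0$ with the following property. Let $\delta<\delta_*$, $\theta\geq1$, and let $g=G+\delta(h+w)$ with
\begin{equation}\label{adm}
|w|_r\leq c_*\,,\qquad |w|_{r+j}\leq C_j^*\theta^j\,,\quad\forall j\geq1\,.
\end{equation}
Then $\diff S(g)$ has a right inverse $E(g)$ satisfying
\begin{equation}\label{riest}
|E(g)u|_j\leq C_j\,\delta^{-1}\big(|u|_{j+d}+\theta^{j+d}|u|_0\big)\,,\qquad\forall j\geq0\,.
\end{equation}
The constants $C_j$ depend on the sequence $(C_j^*)$, but not on $\delta$, $\theta$ or $w$.
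\end{thm}

{\bf Ideas of proof of Theorem \ref{ri}.} As in \cite{ABB}, the operator $\diff S$ is a sum of Fourier integral operators with different phases, and we treat low and high frequencies separately.

\noindent{\bf 1)} At $G+\delta h$, transverse traceless variations contribute to $\diff S$ at order $\delta$, by beating with the waves of $h$. For a circularly polarized wave this coupling is non-zero at \emph{every} zero of the Bessel multiplier (Lemma \ref{coupling}). The beats also create side bands. We arrange that these avoid the zeros, so that conformal variations remove them.

\noindent{\bf 2)} At high frequency, a covector is conormal to two spheres of the family. Conformal variations affect both in the same way. Transverse traceless variations distinguish them, provided that the sum of their traceless second fundamental forms is non-zero. For $n=3$ this sum has to vanish somewhere, but we can use conformal variations to move from one sphere to the next, and we reach a good covector in a bounded number of steps. This is a discrete version of the geometric control condition of \cite{BLR}.

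\noindent{\bf 3)} The two steps yield a right inverse up to an error which is small on $C^0$ and gains one derivative. An interpolation argument gives tame estimates for its Neumann series (Lemma \ref{neumann}).

The use of oscillations whose quadratic effect solves the averaged equation goes back to Nash \cite{Nash}. For their effect on curvature compare \cite{Bur,Loh}.

{\bf Structure of the paper.} Section \ref{s2} collects the analytic tools. We define $S$ in Section \ref{s3} and study its differential in Section \ref{s4}. The waves are constructed in Section \ref{s5}. Theorem \ref{ri} is proved in Section \ref{s6}, and Theorem \ref{main} and its corollary in Section \ref{s7}.

{\bf Notation.} We write $a\lesssim b$ if $a\leq Cb$ with $C$ independent of $\delta$, $\theta$ and $w$. The constant may depend on $(M,g_0)$ and on the number of derivatives involved. The Euclidean metric of $\R^n$ is $\eu$, its closed unit ball is $\B$, and $\Sp:=\partial\B$. The traceless part of a symmetric two-tensor $k$ is $k^\circ$. For $\xi\neq0$, we let $\Pi_\xi$ be the orthogonal projection onto the traceless symmetric tensors which annihilate $\xi$. Linear operators and scalar products are extended complex-linearly.

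\section{Functional setting}\label{s2}

{\bf Blown-up coordinates.} Fix a finite atlas of $M$, a subordinate partition of unity $\zeta_\alpha$, and cut-offs $\tilde\zeta_\alpha$ supported in the charts and equal to one on $\supp\zeta_\alpha$. Dividing the coordinates by $\eps$ we obtain \emph{blown-up coordinates} $x$, in which $G$ has coefficients $g_0(\eps x)$. We define $|u|_j$ as the largest $C^j$-norm of the components of the tensors $\zeta_\alpha u$ in these coordinates. Uniformly in $\eps$ we have
\begin{equation}\label{interp}
|u|_j\lesssim|u|_i^{\frac{k-j}{k-i}}\,|u|_k^{\frac{j-i}{k-i}}\,,\qquad i\leq j\leq k\,,\quad i<k\,.
\end{equation}
Let $\psi\in C_c^\infty(\R^n)$ be real, even and equal to one near the origin, and let $D=-i\partial_x$. The mollifiers $\Mo_\mu u:=\sum_\alpha\tilde\zeta_\alpha\,\psi(D/\mu)(\zeta_\alpha u)$, $\mu\geq1$, satisfy
\begin{equation}\label{moll}
|\Mo_\mu u|_j\lesssim\mu^{j-i}|u|_i\,,\qquad|u-\Mo_\mu u|_i\lesssim\mu^{i-j}|u|_j\,,\qquad i\leq j\,.
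\end{equation}

{\bf Regular families.} Our objects depend on $\delta$ and on a scale $\theta\geq1$. A family $u$ is \emph{regular of depth $s$} if $|u|_j\lesssim\theta^{\max\{j-s,0\}}$ for all $j$. We use the same term for functions on the unit ball and sphere bundles of $G$, for homogeneous symbols restricted to $|\xi|=1$, and for maps, through their displacement in blown-up coordinates. By the chain rule, for $s\geq1$ this class is closed under products, compositions and inversion of uniformly invertible maps. A derivative lowers the depth by one.

The metric will be regular of a large depth $r$, chosen in Section \ref{s6}. \emph{Regular} will mean regular of depth $r-s_0$, with $s_0$ independent of $r$. In each case the derivatives up to that depth are bounded in terms of the $C^r$-norm of the metric alone.

{\bf Tame operators.} A family of linear operators $K$ is \emph{tame} if there is $d$ such that
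\[
|Ku|_j\lesssim|u|_{j+d}+\theta^{j+d}|u|_0\,,\qquad\forall j\geq0\,.
\]
By \eqref{interp}, sums and products of tame operators are tame. The size of the loss $d$ is irrelevant in the next lemma, which replaces the asymmetric tame estimates of \cite{ABB}.

\begin{lem}\label{neumann}{\bf (Inverse of a smoothing contraction)}
Let $K$ be tame, with $|Ku|_0\leq\frac12|u|_0$ and $|Ku|_1\lesssim|u|_0$. Then $\Id-K$ is invertible on $C^\infty(M)$ and its inverse is tame.
\end{lem}

\begin{proof}
Fix $j\geq1$, let $\mu_0\geq\theta$ and $\mu_i:=2^i\mu_0$. Write $u=\sum_{i\geq0}u_i$ with $u_0:=\Mo_{\mu_0}u$ and $u_i:=(\Mo_{\mu_i}-\Mo_{\mu_{i-1}})u$. Put $b_0:=|u|_0$ and $b_i:=\mu_i^{-j}|u|_j$ for $i\geq1$. By \eqref{moll} and the hypotheses, for every $k>j$,
\[
|Ku_i|_1\lesssim b_i\,,\qquad|Ku_i|_k\lesssim\mu_i^{k+d}\,b_i\,.
\]
Choose $k$ so large that $(k+d)(j-1)/(k-1)\leq j-\frac12$. Then \eqref{interp} gives $|Ku_i|_j\lesssim\mu_i^{j-1/2}b_i$, and therefore
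\[
|Ku|_j\lesssim\mu_0^{-1/2}|u|_j+\mu_0^{j}|u|_0\,.
\]
Taking for $\mu_0$ a large multiple of $\theta$, we get $|Ku|_j\leq\frac12|u|_j+C_j\theta^j|u|_0$. By induction $|K^iu|_j\leq2^{-i}(|u|_j+2iC_j\theta^j|u|_0)$, and we sum over $i$.
\end{proof}

{\bf Averaging and pseudo-differential operators.} The following operators are tame.
\begin{enumerate}
\item Differential operators with regular coefficients.
\item The averages $u\mapsto\int b(y,z)\,u(\Psi(y,z))\,\diff z$ over the unit ball or sphere of $T_yM$, where $b$ and $\Psi$ are regular. This follows by differentiating under the integral sign.
\item Their adjoints, if in local trivializations $\partial_y\Psi$ is close to the identity. Changing variables from $y$ to $\Psi(y,z)$, these are locally averages of the same type.
\item The operators $\Op(p)$, for a regular homogeneous symbol $p$. They are defined in blown-up charts by $(2\pi)^{-n}\iint e^{i(x-x')\cdot\xi}p(x,\xi)u(x')\,\diff x'\diff\xi$, with smooth cut-offs to $|\xi|\geq1$ and $|x-x'|\leq1$, and patched by the $\zeta_\alpha$. A fixed number of integrations by parts in $x'$ makes the integral absolutely convergent, and the estimate follows.
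\end{enumerate}

{\bf Fourier integral operators.} We use the following standard facts, see \cite[Chapter VI]{GS} and \cite[Sections 18.2 and 25.1--25.3]{Hor}.

\noindent{\bf (F1)} Let $\Omega_y$ be a smooth family of domains with boundaries $\Sigma_y$. Assume that the twisted conormal bundle of $\{(y,x):x\in\Sigma_y\}$ is the union of the graphs of two homogeneous canonical transformations $\chi_\pm$, where the sign $+$ refers to outward conormals $(x,\xi)$. Then $u\mapsto\int_{\Sigma_y}b(y,\cdot)u$ is a sum of two Fourier integral operators of order $-\frac{n-1}2$ associated with $\chi_\pm$. Their principal symbols are $b\,s_\pm$, where $s_\pm$ is elliptic and independent of $b$. Likewise $u\mapsto\int_{\Omega_y}b(y,\cdot)u$ is such a sum of order $-\frac{n+1}2$, with principal symbols $\pm(i|\xi|)^{-1}b\,s_\pm$.

\noindent{\bf (F2)} Under composition of properly supported operators associated with canonical graphs, orders add, canonical transformations compose and principal symbols multiply. Adjoints correspond to inverse transformations and conjugate symbols. If the principal symbol vanishes, the order drops by one. An operator of order $\mu$ maps $H^s_{\rm loc}$ to $H^{s-\mu}_{\rm loc}$.

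\noindent{\bf (F3)} The constants in any finite number of these estimates depend only on finitely many derivatives of the amplitudes and of the defining function of the hypersurface, and on lower bounds for the relevant Jacobians.

The kernels of our operators are supported within a bounded $G$-distance of the diagonal. Hence (F1)--(F3) are applied in balls of fixed radius in blown-up coordinates. They give constants independent of $\delta$ and $\theta$ as soon as the data are regular of sufficiently large depth.

\section{The non-linear operator $S$}\label{s3}

We first work in $\R^n$, following \cite{Ye,PX}. Let $\gamma$ be a metric on $2\B$ which is $C^{10}$-close to $\eu$, and let $\rho\in C^{2,1/2}(\Sp)$ be small. Let $\mathcal A(\gamma,\rho)$ be the $\gamma$-area of the graph $\{(1+\rho(\omega))\omega:\omega\in\Sp\}$ minus $n-1$ times the enclosed volume. Its $L^2(\Sp)$-gradient $\mathcal E(\gamma,\rho)$ with respect to $\rho$ is a positive multiple of $H-(n-1)$, where $H$ now stands for the mean curvature of the graph.

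We have $\mathcal E(\eu,0)=0$ and $\partial_\rho\mathcal E(\eu,0)=-(\Delta_\Sp+n-1)$, which is invertible on the orthogonal complement of the linear functions. By the implicit function theorem there is a unique small $\rho(\gamma)$, orthogonal to the linear functions, such that
\begin{equation}\label{LS}
\mathcal E(\gamma,\rho(\gamma))=\lambda(\gamma)\cdot\omega\qquad\text{for some }\lambda(\gamma)\in\R^n\,.
\end{equation}
The map $\gamma\mapsto\rho(\gamma)$ is at least of class $C^4$ from $C^{10}$ to $C^{2,1/2}$, and it is $O(n)$-equivariant. We set $s(\gamma):=\mathcal A(\gamma,\rho(\gamma))$.

From now on $g$ is a metric on $M$ such that $\delta^{-1}(g-G)$ is regular of depth $r$, and $\delta$ is small. For $y\in M$ let $\gamma_y$ be the pull-back of $g$ by the exponential map of $G$ at $y$, and put $\rho_y:=\rho(\gamma_y)$. We denote by $\Sigma_y=\partial\Omega_y\subset M$ the image of the graph of $\rho_y$, and we define
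\[
S(g)(y):=s(\gamma_y)\,.
\]
Since $s$ is of class $C^4$, for $|k|_{10}$ small we have
\begin{equation}\label{quad}
|\diff S(g)k|_0\lesssim|k|_{10}\,,\qquad|S(g+k)-S(g)-\diff S(g)k|_0\lesssim|k|_{10}^2\,.
\end{equation}

\begin{lem}\label{regular}{\bf (Regularity of the family)}
The functions $\delta^{-1}\rho_y(\omega)$ and $S(g)$ are regular. The Gauss map of $\{\Sigma_y\}$ is a diffeomorphism. The hypothesis of {\rm(F1)} holds with regular $\chi_\pm$. In blown-up coordinates in which $G$ is Euclidean at a given point, on bounded sets and for $|\xi|=1$,
\begin{equation}\label{chi}
\chi_\pm(x,\xi)=(x\mp\xi,\xi)+O(\delta)\,.
\end{equation}
\end{lem}

\begin{proof}
In normal coordinates $G=\eu+O(\eps^2)$ with all derivatives, so $\delta^{-1}(\gamma_y-\eu)$ is regular jointly in $y$ and in the point of $2\B$. Project \eqref{LS} orthogonally to the linear functions and divide by $\delta$. This gives an elliptic equation for $\delta^{-1}\rho_y$ with uniformly invertible linearization. Differentiate it $j$ times, in $y$ and along rotations of $\Sp$. The $j$-th derivative of $\delta^{-1}\rho_y$ solves the linearized equation, and the right-hand side consists of the terms of the chain rule which contain only lower derivatives of $\delta^{-1}\rho_y$. By the Schauder estimate and induction, its $C^{2,1/2}$-norm is $\lesssim\theta^{\max\{j+3-r,0\}}$. Regularity of $S(g)$ follows.

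Locally the Gauss map is $(y,\omega)\mapsto(y+\omega,\omega)+O(\delta)$ in $C^1$. It is thus a local diffeomorphism, homotopic to the time-one geodesic flow of $G$, and hence a diffeomorphism. The conormal bundle of the incidence hypersurface is $O(\delta)$-close in $C^1$ to that of $\{|x-y|=1\}$, which gives the remaining claims.
\end{proof}

\begin{lem}\label{zollcrit}{\bf (Zoll criterion)}
If $S(g)$ is constant, then $\{\Sigma_y\}$ is a Zoll family of constant mean curvature $n-1$.
\end{lem}

\begin{proof}
Fix $y$ and write the nearby spheres $\Sigma_{y'}$ as radial graphs in normal coordinates at $y$. By Lemma \ref{regular}, the derivative of this graph in a direction $b\in T_yM$ is $\dot\rho=b\cdot\omega+O(\delta|b|)$. By \eqref{LS},
\[
0=\partial_bS(g)(y)=\int_\Sp\dot\rho\,\big(\lambda(\gamma_y)\cdot\omega\big)\,.
\]
Taking $b=\lambda(\gamma_y)$ we find $\lambda(\gamma_y)=0$. So $\Sigma_y$ has mean curvature $n-1$.
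\end{proof}

\section{The linearized operator $\diff S$}\label{s4}

The constraint imposed on $\rho$ does not depend on the metric. Hence, by \eqref{LS}, the variation of $\rho$ does not contribute to $\diff S$, and
\begin{equation}\label{dS}
\diff S(g)k\,(y)=\frac12\int_{\Sigma_y}\big(\tr_gk-k(\nu,\nu)\big)-\frac{n-1}2\int_{\Omega_y}\tr_gk\,,
\end{equation}
where $\nu$ is the outward unit normal. In particular $|\diff S(g)k|_0\lesssim|k|_0$.

{\bf Two types of variations.} The map $\xi\mapsto|\xi|^4\Pi_\xi$ is a homogeneous polynomial of degree four. Inserting in it the symmetrized fourth covariant derivative of $g$, we obtain a differential operator $\cP_g$ on symmetric two-tensors, with $g$-traceless values. For functions $u$ and tensors $v$ we define
\begin{equation}\label{L}
L_0u:=\diff S(g)[ug]\,,\qquad L_1v:=\delta^{-1}\diff S(g)[\cP_gv]\,,\qquad L(u,v):=L_0u+L_1v\,.
\end{equation}
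By \eqref{dS}, $L_0u=\frac{n-1}2\big(\int_{\Sigma_y}u-n\int_{\Omega_y}u\big)$. The next lemma shows that $L_1$ is bounded in spite of the factor $\delta^{-1}$.

\begin{lem}\label{cancel}{\bf (Cancellation in $L_1$)}
There are a regular tensor $\Theta_y$ and a regular vector field $N_y$ on $\Omega_y$, and a third order operator $\mathcal C$ with regular coefficients, such that
\begin{equation}\label{L1}
L_1v\,(y)=-\frac12\int_{\Omega_y}\big(\langle\cP_gv,\Theta_y\rangle+\langle\mathcal Cv,N_y\rangle\big)\,.
\end{equation}
On $\Sigma_y$ we have $\Pi_\nu\Theta_y=\delta^{-1}\mathring A$, where $\mathring A$ is the traceless second fundamental form. The operator $L$ is tame.
\end{lem}

\begin{proof}
In normal coordinates $z$ at $y$, the difference $\nu-z$ on $\Sigma_y$ is $\delta$ times a regular function. Extending it radially with a cut-off, we get an extension $N_y$ of $\nu$ to $\Omega_y$ such that $\delta^{-1}(N_y-z)$ is regular. Then
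\[
\Theta_y:=\tfrac12\delta^{-1}(\mathcal L_{N_y}g)^\circ
\]
is regular, and $\frac12\mathcal L_{N_y}g$ restricts to the second fundamental form on $T\Sigma_y$.

The fifth order symbol of $\dv_g\cP_g$ vanishes. Commuting covariant derivatives, we see that $\dv_g\cP_gv$ is a sum of contractions of $\nabla^i\mathrm{Rm}_g$ with $\nabla^{3-i}v$. Since $\delta^{-1}\mathrm{Rm}_g$ is regular, $\mathcal C:=\delta^{-1}\dv_g\cP_g$ is as required. For traceless $k$, formula \eqref{dS} reads $\diff S(g)k=-\frac12\int_{\Sigma_y}k(\nu,N_y)$, and the divergence theorem gives \eqref{L1}. Tameness follows from Section \ref{s2}.
\end{proof}

{\bf The Euclidean differential.} Write
\[
\int_\B e^{i\xi\cdot z}\,\diff z=F\big(\tfrac12|\xi|^2\big)=(2\pi)^{n/2}|\xi|^{-n/2}J_{n/2}(|\xi|)\,.
\]
We omit the argument of $F$. Then $F'=-(2\pi)^{n/2}|\xi|^{-n/2-1}J_{n/2+1}(|\xi|)$, and Bessel's equation reads $|\xi|^2F''+(n+2)F'+F=0$. The divergence theorem and \eqref{dS} give, for a constant tensor $k$,
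\begin{equation}\label{flat}
\diff s(\eu)[e^{i\xi\cdot z}k]=\tfrac12F'\,\big(|\xi|^2\tr k-k(\xi,\xi)\big)\,.
\end{equation}
Thus $\diff s(\eu)$ vanishes on transverse traceless waves, and on conformal variations it is the multiplier
\[
m(\xi):=\tfrac{n-1}2|\xi|^2F'\,,\qquad\text{with zero set}\qquad\cZ:=\{0\}\cup\{\xi:J_{n/2+1}(|\xi|)=0\}\,.
\]
The set $\cZ\setminus\{0\}$ is a union of spheres, which we call \emph{shells}. Their radii are larger than one and uniformly separated. The functions $J_{n/2}$ and $J_{n/2+1}$ have no common positive zeros, and their asymptotics \cite{Wat} give
\begin{equation}\label{Flow}
|F|\gtrsim|\xi|^{-(n+1)/2}\qquad\text{on the shells}\,.
\end{equation}
Note that \eqref{flat} vanishes for \emph{all} $k$ when $\xi\in\cZ$.

{\bf Coupling with a wave.} Let $\eta\neq0$ and let $p=e_1+ie_2$, with $e_1,e_2$ orthonormal and orthogonal to $\eta$. Here we need $n\geq3$. We consider the circularly polarized wave
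\[
f_{\eta,p}(z):=e^{i\eta\cdot z}\,p\otimes p\,.
\]
For symmetric tensors $f,v$ on $2\B$ let
\[
Q(f,v):=\frac{\diff}{\diff\delta}\Big|_{\delta=0}\diff s(\eu+\delta f)[\cP_{\eu+\delta f}\,v]\,.
\]
Let $\mathring A'(f)(\nu)$ be the derivative at $\delta=0$ of the traceless second fundamental form of the graph of $\rho(\eu+\delta f)$, at the point over $\nu\in\Sp$. For constant tensors $v$ we define
\begin{align*}
c_{\eta,p}(\xi)v&:=Q\big(f_{\eta,p},\,e^{i(\xi-\eta)\cdot z}v\big)\,,\qquad q(\eta,p):=\diff^2s(\eu)\big[f_{\eta,p},\overline{f_{\eta,p}}\big]\in\R\,,\\
\cD_{\eta,p}(\nu)&:=e^{-i\eta\cdot\nu}\mathring A'(f_{\eta,p})(\nu)+e^{i\eta\cdot\nu}\mathring A'(f_{\eta,p})(-\nu)\,.
\end{align*}
So $e^{i\eta\cdot x}\cD_{\eta,p}(\nu)$ is the first variation of the sum of the traceless second fundamental forms of the two spheres through $x$ with normals $\pm\nu$.

\begin{lem}\label{coupling}{\bf (The coupling does not vanish)}
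There is $\kappa>0$ such that, if $0<|\eta|\leq\kappa$, then
\begin{enumerate}
\item[(i)] $c_{\eta,p}(\xi)\neq0$ for all $\xi\in\cZ$;
\item[(ii)] $q(\eta,p)>0$;
\item[(iii)] $\cD_{\eta,p}(\nu)\neq0$ for all $\nu\in\Sp$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Step 1: reduction to $\Theta$.} For the metric $\eu+\delta f$ write $N=z+\delta N'+O(\delta^2)$. As $\delta\to0$, the tensor of Lemma \ref{cancel} tends to
\[
\Theta(f)=\tfrac12\big(z\cdot\nabla f+\mathcal L_{N'}\eu\big)^\circ\,,\qquad\text{and}\qquad\Pi_\nu\Theta(f)(\nu)=\mathring A'(f)(\nu)\,.
\]
If $f=f_{\eta,p}$ and $v$ has frequency $\xi-\eta$, then the limit of $\mathcal Cv$ is a plane wave of frequency $\xi$. For $\xi\in\cZ$ it does not contribute to \eqref{L1}, because $\int_\B ze^{i\xi\cdot z}=-iF'\xi=0$. Hence
\begin{equation}\label{cxi}
c_{\eta,p}(\xi)v=-\tfrac12|\xi-\eta|^4\int_\B e^{i(\xi-\eta)\cdot z}\big\langle\Pi_{\xi-\eta}v,\Theta(f_{\eta,p})\big\rangle\,,\qquad\xi\in\cZ\,.
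\end{equation}
Neither this integral nor $\Pi_\nu\Theta(\nu)$ depends on the choice of the extension $N$.

{\bf Step 2: computation of $\Theta$.} If $f=\mathcal L_Y\eu$, then to first order in $\delta$ the metric is flat and the graph is a unit sphere for it. Taking for $N$ the position vector from its center, we get $\Theta=0$. By the linearized form of normal coordinates, we may therefore replace $f_{\eta,p}$ by
\[
f_R+O(|\eta|^3)\,,\qquad(f_R)_{ij}:=-\tfrac13R_{iajb}z^az^b\,,
\]
where the error is estimated in every $C^k(2\B)$, and $R$ is the linearized curvature of $f_{\eta,p}$ at the origin. Explicitly,
\begin{equation}\label{curv}
R(X,\nu,X,\nu)=\tfrac12\big((\eta\cdot\nu)(p\cdot X)-(p\cdot\nu)(\eta\cdot X)\big)^2\,,\qquad\Ric=\tfrac12|\eta|^2p\otimes p\,.
\end{equation}
In particular $\Ric$ is traceless.

For $f_R$ the mean curvature of $\Sp$ has first variation $-\frac13\Ric(\omega,\omega)$, a spherical harmonic of degree two. The first variation $\rho'$ of the graph solves $(\Delta_\Sp+n-1)\rho'=-\frac13\Ric(\omega,\omega)$, so that $\rho'=\Ric(\omega,\omega)/(3n+3)$. Since $f_R(z,\cdot)=0$, the condition $N=\nu$ on the graph means $N'=-\rho'\omega-\nabla_\Sp\rho'$ on $\Sp$. We can take $N'=(\Ric(z,z)z-2\Ric z)/(3n+3)$. Thus $\Theta(f_{\eta,p})$ may be replaced by $\Theta_R+O(|\eta|^3)$ in every $C^k(\B)$, where
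\[
\Theta_R(z):=\Big(-\tfrac13R(\cdot,z,\cdot,z)+\frac{\Ric z\otimes z+z\otimes\Ric z-2\Ric}{3(n+1)}\Big)^\circ\,.
\]
For $\nu\in\Sp$ we obtain $\Pi_\nu\Theta_R(\nu)=-\frac13W(\nu)$, with
\[
W(\nu):=\Pi_\nu T\,,\qquad T:=R(\cdot,\nu,\cdot,\nu)+\tfrac2{n+1}\Ric\,.
\]

{\bf Step 3: $|W(\nu)|\gtrsim|\eta|^2$ for all $\nu$.} Multiplying $p$ by a unit complex number, we may assume that $p\cdot\nu$ is real, that is, $e_2\perp\nu$. By \eqref{curv},
\[
T(e_2,e_2)=-\tfrac12(\eta\cdot\nu)^2-\tfrac1{n+1}|\eta|^2\,.
\]
If $X$ is a real unit vector orthogonal to $\nu$ and $e_2$, then $p\cdot X$ is real and $T(X,X)\geq0$. So $W(X,X)-W(e_2,e_2)\geq|\eta|^2/(n+1)$, which proves the claim. Since $\cD_{\eta,p}(\nu)=-\frac23W(\nu)+O(|\eta|^3)$, this gives (iii).

{\bf Step 4: the shells.} Let $\xi=|\xi|\nu$ lie on a shell. There $F'=0$ and $|\xi|^2F''=-F$, so that $\int_\B z_az_be^{i\xi\cdot z}=F\nu_a\nu_b$. Since $\Theta_R$ is an even polynomial of degree two,
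\[
\int_\B e^{i\xi\cdot z}\Theta_R=F\,\Theta_R(\nu)\,.
\]
Integration by parts and stationary phase give $|\int_\B e^{i\xi\cdot z}b|\lesssim|\xi|^{-(n+1)/2}\|b\|_{C^k}$, with $k=k(n)$. Also $\Pi_{\xi-\eta}=\Pi_\nu+O(|\eta|)$. For $v=\overline{W(\nu)}/|W(\nu)|$, the integral in \eqref{cxi} therefore equals
\[
-\tfrac13F\,|W(\nu)|+O\big(|\eta|^3|\xi|^{-(n+1)/2}\big)\,.
\]
By \eqref{Flow} and Step 3 this is non-zero for $|\eta|\leq\kappa$, with $\kappa$ independent of $\xi$.

{\bf Step 5: the origin.} From $\int_\B z_az_b=|\B|\delta_{ab}/(n+2)$ we get $\int_\B\Theta_R=-|\B|\Ric/(n+2)$. The bilinear form $Q(f,v)$ differs from $\diff^2s(\eu)[f,\cP_\eu v]$ by $\diff s(\eu)$ applied to the variation of $\cP v$. This term vanishes at total frequency zero, by \eqref{flat}. Hence \eqref{cxi} gives
\[
q(\eta,p)=|\eta|^{-4}c_{\eta,p}(0)(\bar p\otimes\bar p)=\frac{|\B|}{n+2}|\eta|^2+O(|\eta|^3)\,.
\]
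This proves (ii), and (i) at $\xi=0$.
\end{proof}

\section{The waves and the approximate solution}\label{s5}

In this section, lengths of covectors on $M$ are measured with $g_0$, and the functions of Section \ref{s4} are computed in the Euclidean spaces $(T_xM,g_0)$.

Cover $M$ by $n_1$ coordinate balls whose coordinates extend beyond their closures. In each ball choose
\[
n_2:=(2n_1+1)(n-1)+1
\]
linear functions of the coordinates, any $n$ of which are independent. Call all these functions $\ell_1,\ldots,\ell_J$, with $J=n_1n_2$, and scale them so that $|\diff\ell_j|\leq1$. By compactness there is $c_0\in(0,1)$ such that $|\diff\ell_j|\geq c_0$ and such that, for each unit vector $\nu$, at most $n-1$ of the functions belonging to any one ball satisfy $|\diff\ell_j(\nu)|<c_0$.

Fix $t>0$ smaller than $c_0/5$, than $\kappa$, and than a third of the smallest distance between two components of $\cZ$. Set
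\[
\varphi_j:=t^j\ell_j\,,\qquad\eta_j:=\diff\varphi_j\,.
\]
On the ball of $\ell_j$ choose a smooth polarization $p_j=e_1+ie_2$ orthogonal to $\eta_j$. Choose a partition of unity subordinate to the balls, and let $\tilde a_j$ be its member attached to the ball of $\ell_j$. By Lemma \ref{coupling}(ii) we can define $a_j:=\tilde a_j\big(\sum_i\tilde a_i^2q(\eta_i,p_i)\big)^{-1/2}$, so that
\begin{equation}\label{norm}
\sum_{j=1}^Ja_j^2\,q(\eta_j,p_j)\equiv1\,.
\end{equation}
For negative indices put $\varphi_{-j}:=-\varphi_j$, $\eta_{-j}:=-\eta_j$, $p_{-j}:=\bar p_j$ and $a_{-j}:=a_j$. The tensor in Theorem \ref{ri} is
\[
h:=\eps^{-2}\sum_{0<|l|\leq J}a_l\,e^{i\varphi_l/\eps}\,p_l\otimes p_l\,.
\]
It is real, and $|h|_j\lesssim1$ for all $j$. If $g=G+\delta(h+w)$ satisfies \eqref{adm}, then in $C^{10}(2\B)$
\begin{equation}\label{freeze}
\delta^{-1}(\gamma_y-\eu)=h^y+O(c_*+\delta)\,,\qquad h^y:=\sum_la_l(y)\,e^{i\varphi_l(y)/\eps}f_{\eta_l(y),p_l(y)}\,.
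\end{equation}

We say that $l$ is \emph{present} at $x$ if $x\in\supp a_l$. The covectors $\eta_l(x)$, for $l$ present, are distinct, because $c_0t^{|l|}\leq|\eta_l|\leq t^{|l|}$.

\begin{lem}\label{nonres}{\bf (Non-resonance)}
Let $x\in M$, let $\nu$ be a unit covector at $x$, and let $\mu\in[1,\infty]$. There is $j>0$ with $a_j(x)>0$ such that, for every $l\neq j$ present at $x$,
\begin{equation}\label{tie}
2\nu\cdot(\eta_l-\eta_j)+\mu^{-1}|\eta_l-\eta_j|^2\neq0\,.
\end{equation}
\end{lem}

\begin{proof}
Call a present index $l$ \emph{good} if $|\nu\cdot\eta_l|\geq c_0t^{|l|}$. At most $2n_1(n-1)$ present indices are not good. At least $n_2-(n-1)>2n_1(n-1)$ indices $j>0$ are good and have $a_j(x)>0$. Failure of \eqref{tie} means that
\[
\nu\cdot\eta_l+\frac{|\eta_l|^2}{2\mu}=\nu\cdot\eta_j+\frac{2\eta_l\cdot\eta_j-|\eta_j|^2}{2\mu}\,.
\]
If $j$ is good, the right-hand side has the sign of $\nu\cdot\eta_j$, and its modulus lies in $[\frac12c_0t^j,2t^j]$. These intervals are disjoint. So each $l$ can violate \eqref{tie} for at most one good $j>0$. If $l$ is good too, the left-hand side has the sign of $\nu\cdot\eta_l$ and modulus in $[\frac12c_0t^{|l|},2t^{|l|}]$, which forces $l=j$. Thus at most $2n_1(n-1)$ good indices $j$ are excluded, and one remains.
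\end{proof}

\begin{lem}\label{approx}{\bf (Approximate solution)}
There is a real function $u_0$, with $|u_0|_j\lesssim1$ for all $j$, such that
\[
\big|S(G+\delta h+\delta^2u_0G)-s(\eu)-\delta^2\big|_0\lesssim\delta^3\,.
\]
\end{lem}

\begin{proof}
Let $q_{lk}:=\frac12\diff^2s(\eu)[f_{\eta_l,p_l},f_{\eta_k,p_k}]$, a smooth function where both waves are defined. If $l+k\neq0$ and both indices are present, then $0<|\eta_l+\eta_k|\leq2t$, so $m(\eta_l+\eta_k)\neq0$. Define
\[
u_0:=-\sum_{l+k\neq0}\frac{a_la_k\,q_{lk}}{m(\eta_l+\eta_k)}\,e^{i(\varphi_l+\varphi_k)/\eps}\,.
\]
In normal coordinates at $y$ the metric is $\eu+\delta h^y+\delta^2u_0^y\,\eu+O(\eps)$ in $C^{10}$, where $u_0^y$ is obtained by freezing the amplitudes and linearizing the phases. We expand $s$ to second order. The term of order $\delta$ vanishes by \eqref{flat}. The coefficient of $\delta^2$ is
\[
\tfrac12\diff^2s(\eu)[h^y,h^y]+\diff s(\eu)[u_0^y\,\eu]=\sum_{j=1}^Ja_j^2\,q(\eta_j,p_j)=1\,,
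\]
by \eqref{norm}. The remainder is $O(\delta^3+\eps)=O(\delta^3)$.
\end{proof}

\section{Right-invertibility of $\diff S$ and proof of Theorem \ref{ri}}\label{s6}

Throughout this section $g=G+\delta(h+w)$ satisfies \eqref{adm}. We construct a tame right inverse of the operator $L$ in \eqref{L}. Since $L$ is real, we may work with complex-valued functions and take the real part at the end.

{\bf High frequencies.} By Lemma \ref{regular}, a non-zero covector $(x,\xi)$ is an outward conormal of exactly one sphere of the family, and an inward conormal of exactly one. Let $\mathring A_\pm(x,\xi)$ be their traceless second fundamental forms at $x$, each taken with respect to the outward normal. Define
\[
\cD(x,\xi):=\delta^{-1}(\mathring A_++\mathring A_-)\,,\qquad\chi:=\chi_+^{-1}\circ\chi_-\,.
\]
Both are regular.

\begin{lem}\label{control}{\bf (Control condition)}
There is $c_1>0$ such that, if $c_*$ and $\delta$ are small, then
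\[
\max_{0\leq k<2J}\big|\cD(\chi^k(x,\xi))\big|\geq4c_1\,,\qquad\forall\,(x,\xi)\,.
\]
\end{lem}

\begin{proof}
Let $\nu=\xi/|\xi|$. By \eqref{chi}, $\chi^k(x,\nu)=(x+2k\nu,\nu)+O(\delta)$ for $k<2J$. By \eqref{freeze} and the differentiability of $\rho(\gamma)$, the tensor $\cD(\chi^k(x,\xi))$ equals, up to $O(c_*+\delta)$,
\[
\cD_k:=\sum_la_l(x)\,e^{i\vartheta_l}\,z_l^k\,\cD_{\eta_l,p_l}(\nu)\,,\qquad z_l:=e^{2i\eta_l\cdot\nu}\,,
\]
where $\vartheta_l=\varphi_l(x)/\eps$. We regard the $\vartheta_l$ as arbitrary angles.

Let $j$ be given by Lemma \ref{nonres} with $\mu=\infty$. Since $|\eta_l|\leq t<1$, we have $z_l\neq z_j$ for all present $l\neq j$. Take a polynomial $\sum_{k<2J}b_kz^k$ which equals one at $z_j$ and vanishes at the other $z_l$. Then
\[
\sum_kb_k\cD_k=a_j(x)\,e^{i\vartheta_j}\,\cD_{\eta_j,p_j}(\nu)\neq0
\]
by Lemma \ref{coupling}(iii). So $\max_k|\cD_k|$ is a positive continuous function of $(x,\nu,\vartheta)$, which ranges over a compact set. The lemma follows.
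\end{proof}

\begin{lem}\label{high}{\bf (Parametrix)}
If $r$ is large and $c_*,\delta$ are small, there is a tame operator $E_\infty$ such that $K_\infty:=\Id-LE_\infty$ satisfies
\[
|K_\infty f|_1\leq C_\infty|f|_0\,.
\]
The constant $C_\infty$ does not increase when $c_*$ and $\delta$ are decreased.
\end{lem}

\begin{proof}
We write $\equiv$ for equality up to finite sums of Fourier integral operators whose order is lower by one. All such identities follow from (F1) and (F2).

{\bf Step 1: the two branches.} Let $\mathcal Tu:=\int_{\Sigma_y}u$, $\mathcal Vu:=\int_{\Omega_y}u$ and $\Lambda:=\Op(|\xi|_g)$. Set
\[
F_\pm:=\tfrac12(\mathcal T\pm i\mathcal V\Lambda)\,.
\]
By (F1), $F_\pm$ has principal symbol $s_\pm$ on the graph of $\chi_\pm$, and zero on the other graph. By Lemma \ref{cancel},
\[
L_0\equiv\tfrac{n-1}2(F_++F_-)\,,\qquad L_1\equiv F_+\Op(b_+)+F_-\Op(b_-)\,,
\]
where
\[
b_\pm v:=\pm\tfrac i2|\xi|^3\langle v,\delta^{-1}\mathring A_\pm\rangle\,.
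\]
The term containing $\mathcal C$ in \eqref{L1} is of lower order, because $\mathcal C$ has order three and $\cP_g$ has order four.

Up to lower order, $F_+(\mathcal T^*-i\Lambda\mathcal V^*)$ is an elliptic pseudo-differential operator. Its principal symbol $\sigma_0$ is, by stationary phase, a smooth function of finitely many derivatives of $g$ and of the family $\Sigma_y$, and hence is regular. Put
\[
F^\flat:=(\mathcal T^*-i\Lambda\mathcal V^*)\Op(1/\sigma_0)\,,\qquad U:=F^\flat F_-\,.
\]
Then $F_+F^\flat\equiv\Id$ and $F_+U\equiv F_-$. Up to lower order, $U$ is an operator of order zero associated with $\chi$. In particular
\begin{equation}\label{step1}
\tfrac2{n-1}L_0\equiv F_+(\Id+U)\,.
\end{equation}

{\bf Step 2: separating the branches.} Let $\beta$ be a smooth function of $|\cD|^2$ which vanishes where $|\cD|\leq c_1$ and equals one where $|\cD|\geq2c_1$. Define the regular symbols
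\[
\mathbf v:=-\frac{2i\beta\,\cD}{|\xi|^3|\cD|^2}\,,\qquad\mathbf u:=-\tfrac2{n-1}b_-\mathbf v\,.
\]
Since $(b_+-b_-)\mathbf v=\beta$, we get
\begin{equation}\label{step2}
L_0\Op(\mathbf u)+L_1\Op(\mathbf v)\equiv F_+\Op(\beta)\,.
\end{equation}

{\bf Step 3: propagation.} Let $\tilde\beta\geq0$ be a smooth function of $|\cD|^2$ which vanishes where $|\cD|\leq3c_1$ and equals one where $|\cD|\geq4c_1$. By Lemma \ref{control},
\[
\beta_k:=\frac{\tilde\beta\circ\chi^k}{\sum_{i<2J}\tilde\beta\circ\chi^i}\,,\qquad0\leq k<2J\,,
\]
is a regular partition of unity, and $\beta\circ\chi^k=1$ on $\supp\beta_k$. Set
\[
X:=\sum_k\sum_{0\leq i<k}(-U)^i\Op(\beta_k)\,,\qquad Y:=\sum_k(-U)^k\Op(\beta_k)\,.
\]
Then $(\Id+U)X+Y=\sum_k\Op(\beta_k)\equiv\Id$, and $\Op(\beta)Y\equiv Y$. Define
\[
E_0:=\Big(\tfrac2{n-1}X+\Op(\mathbf u)Y\,,\ \Op(\mathbf v)Y\Big)F^\flat\,.
\]
By \eqref{step1} and \eqref{step2},
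\[
LE_0\equiv F_+\big((\Id+U)X+Y\big)F^\flat\equiv\Id\,.
\]

{\bf Step 4: estimates.} The operator $E_0$ is a sum of products of a fixed number of the tame operators listed in Section \ref{s2}, so it is tame. The error $K_0:=\Id-LE_0$ has order $-1$. We now fix $r$ so large that (F3) applies to the finitely many identities above. Then $K_0$ maps $H^s_{\rm loc}$ to $H^{s+1}_{\rm loc}$ for $0\leq s<n$, with bounds on unit balls which depend only on an upper bound for $|h+w|_r$ and on $c_1$. Since $n>\frac n2+1$, the Sobolev embedding gives $|K_0^nf|_1\lesssim|f|_0$. We take $E_\infty:=E_0(\Id+K_0+\dots+K_0^{n-1})$, for which $K_\infty=K_0^n$.
\end{proof}

{\bf Bounded frequencies.} Here we can freeze the coefficients and use Fourier multipliers.

\begin{lem}\label{low}{\bf (Approximate inverse)}
For every $\epsilon_0>0$ there is an operator $E_\flat$, with $|E_\flat f|_j\lesssim|f|_0$ for all $j$, such that, if $c_*$ and $\delta$ are small enough,
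\[
|f-LE_\flat f|_0\leq\epsilon_0|f|_1\,.
\]
\end{lem}

\begin{proof}
By \eqref{moll} we can fix $\mu$ with $|f-\Mo_\mu f|_0\leq\frac12\epsilon_0|f|_1$. Using a partition of unity on $T^*M$, we write $\Mo_\mu f$ as a finite sum of terms $\sigma(\eps x,D)(\zeta_\alpha f)$. Here $\sigma\in C_c^\infty(T^*M)$ is independent of $\eps$, and is supported in as small a neighborhood as we wish of some point $(x_0,\xi_0)$. It suffices to reproduce each term up to an error $O(c_*+\delta)|f|_0$ in $C^0$. We denote equality up to such an error by $\approx$.

For a smooth real phase $\varphi$ on $M$, consider the packet
\[
[\varphi,\sigma]:=e^{i\varphi/\eps}\,\sigma(\eps x,D)(\zeta_\alpha f)\,.
\]
The kernel of $\sigma(\eps x,D)$ decays rapidly, so all derivatives of the packet are $\lesssim|f|_0$. On a $G$-ball of radius three centered at $y$, freezing $\sigma$ at $y$ and linearizing $\varphi$ changes the packet by $O(\eps)|f|_0$ in $C^{10}$.

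The values of $L_0$ and $L_1$ at $y$ involve only this ball. By \eqref{freeze}, they differ from $\diff s(\eu)[\,\cdot\,\eu]$ and $Q(h^y,\cdot)$ by $O(c_*+\delta)$, as functionals on $C^{10}$. Writing $c_l:=c_{\eta_l,p_l}$, we conclude that
\begin{align}
L_0[\varphi,\sigma]&\approx\big[\varphi\,,\ m(\xi+\diff\varphi)\,\sigma\big]\,,\label{pack0}\\
L_1[\varphi,\sigma']&\approx\sum_l\big[\varphi+\varphi_l\,,\ a_l\,c_l(\xi+\diff\varphi+\eta_l)\,\sigma'\big]\,,\label{pack1}
\end{align}
where $\sigma'$ is tensor-valued.

If $\xi_0\notin\cZ$, then $L_0[0,\sigma/m]\approx[0,\sigma]$ and we are done. Suppose that $\xi_0\in\cZ$. We claim that there is $j$ with $a_j(x_0)>0$ and
\begin{equation}\label{side}
\xi_0+\eta_l-\eta_j\notin\cZ\qquad\text{for all }l\neq j\text{ present at }x_0\,.
\end{equation}
Since $0<|\eta_l-\eta_j|\leq2t$, it is enough to ensure that $|\xi_0+\eta_l-\eta_j|\neq|\xi_0|$. For $\xi_0=0$ this is automatic. Otherwise it is \eqref{tie}, with $\nu=\xi_0/|\xi_0|$ and $\mu=|\xi_0|$.

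By Lemma \ref{coupling}(i), if $\supp\sigma$ is small there is $\sigma'$, with the same support, such that $a_jc_j(\xi)\sigma'=\sigma$. Then \eqref{pack1} gives
\[
L_1[-\varphi_j,\sigma']\approx[0,\sigma]+\sum_{l\neq j}[\varphi_l-\varphi_j,\sigma_l]\,,
\]
with symbols $\sigma_l$ supported in $\supp\sigma$, and with only indices present at $x_0$ contributing. By \eqref{side}, $m(\xi+\eta_l-\eta_j)$ does not vanish on $\supp\sigma$. Hence, by \eqref{pack0}, each side band is cancelled by applying $L_0$ to the packet
\[
-\big[\varphi_l-\varphi_j\,,\ \sigma_l/m(\xi+\eta_l-\eta_j)\big]\,.
\]
Summing all these packets defines $E_\flat$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ri}]
Fix $r$ and $C_\infty$ as in Lemma \ref{high}. Apply Lemma \ref{low} with $\epsilon_0=1/(2C_\infty)$, decreasing $c_*$ and $\delta_*$ accordingly. Then
\[
L(E_\infty+E_\flat K_\infty)=\Id-K\,,\qquad K:=(\Id-LE_\flat)K_\infty\,.
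\]
The operator $K$ is tame and $|Kf|_0\leq\frac12|f|_0$. Moreover $|Kf|_1\lesssim|f|_0$, because $LE_\flat$ is uniformly bounded from $C^0$ to $C^1$. By Lemma \ref{neumann},
\[
f\longmapsto(u,v):=(E_\infty+E_\flat K_\infty)(\Id-K)^{-1}f
\]
is a tame right inverse of $L$. By \eqref{L}, the operator $E(g)f:=\mathrm{Re}\,(ug+\delta^{-1}\cP_gv)$ is a right inverse of $\diff S(g)$ on real functions, and it satisfies \eqref{riest}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

We solve $S(g)=s(\eu)+\delta^2$ by Newton's method with smoothing \cite{Mos}. We give the details, since the right inverse is only of size $\delta^{-1}$. Let
\[
\alpha:=\max\{20(d+10),\,2r\}\,,\qquad\theta_0:=\delta^{-1/(2\alpha)}\,,\qquad\theta_{i+1}:=\theta_i^{5/4}\,.
\]
In particular $\delta^{-1}\leq\theta_i^{2\alpha}$ for all $i$. Starting from $g^{(0)}:=G+\delta h+\delta^2u_0G$, define
\[
e_i:=S(g^{(i)})-s(\eu)-\delta^2\,,\qquad k_i:=-E(g^{(i)})e_i\,,\qquad g^{(i+1)}:=g^{(i)}+\Mo_{\theta_{i+1}}k_i\,.
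\]
Write $g^{(i)}=G+\delta(h+w_i)$ and $\tau_i:=\delta^{-2}|e_i|_0$. By \eqref{moll}, there are constants $C_j^*$, depending only on $u_0$ and on the mollifiers, such that
\begin{equation}\label{wi}
|w_i|_{r+j}\leq C_j^*\theta_i^j\Big(\delta+\sum_{l<i}\theta_{l+1}^r\,\delta^{-1}|k_l|_0\Big)\,,\qquad\forall j\geq0\,.
\end{equation}
We use this sequence in \eqref{adm}.

{\bf The inductive step.} We claim that, for $\delta$ small and all $i$, the tensor $w_i$ satisfies \eqref{adm} with $\theta=\theta_i$, and $\tau_i\leq\theta_i^{-\alpha}$. For $i=0$ this follows from Lemma \ref{approx}, since $\tau_0\lesssim\delta=\theta_0^{-2\alpha}$.

Assume that \eqref{adm} holds at step $i$ and that $\tau_i\lesssim\theta_i^{-\alpha'}$, for some $\alpha'\geq\alpha$. By Lemma \ref{regular}, $|e_i|_j\lesssim\theta_i^j$ for all $j$. Interpolating between $|e_i|_0$ and $|e_i|_{100(d+10)}$, we get
\[
|e_i|_{d+10}\lesssim|e_i|_0^{0.99}\,\theta_i^{d+10}\,.
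\]
Then \eqref{riest} yields
\begin{equation}\label{ki}
\delta^{-1}|k_i|_{10}\lesssim\delta^{-0.02}\,\tau_i^{0.99}\,\theta_i^{d+10}\lesssim\theta_i^{-0.9\alpha'}\,,\qquad|k_i|_j\lesssim\delta^{-1}\theta_i^{j+d}\,,\quad\forall j\,.
\end{equation}
Since $e_i+\diff S(g^{(i)})k_i=0$, we deduce from \eqref{quad}, \eqref{dS} and \eqref{moll} that
\[
\tau_{i+1}\lesssim\delta^{-2}|k_i|_{10}^2+\delta^{-2}\big|k_i-\Mo_{\theta_{i+1}}k_i\big|_0\lesssim\theta_i^{-1.8\alpha'}+\theta_i^{6\alpha+d-j/4}\,.
\]
Choosing $j$ large in terms of $\alpha'$, we arrive at
\begin{equation}\label{gain}
\tau_{i+1}\lesssim\theta_{i+1}^{-1.44\,\alpha'}\,,
\end{equation}
with a constant independent of $i$ and $\delta$.

Take $\alpha'=\alpha$. If $\delta$ is small, then $\theta_0$ is large and \eqref{gain} gives $\tau_{i+1}\leq\theta_{i+1}^{-\alpha}$. By \eqref{ki} and $\alpha\geq2r$, the bracket in \eqref{wi} at step $i+1$ is $\lesssim\delta+\sum_l\theta_l^{-\alpha/4}$, which tends to zero with $\delta$. So $w_{i+1}$ satisfies \eqref{adm}, and the claim is proved.

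{\bf Convergence.} Now fix $\delta$. Applying \eqref{gain} repeatedly, we see that $\tau_i$ decays faster than any power of $\theta_i$. By \eqref{ki}, so does $|k_i|_0$. Since $|\Mo_{\theta_{i+1}}k_i|_j\lesssim\theta_{i+1}^j|k_i|_0$, the metrics $g^{(i)}$ converge in $C^\infty$. The limit $g^{(\infty)}$ satisfies $|g^{(\infty)}-G|_r\lesssim\delta$, and $S(g^{(\infty)})$ is constant.

Lemma \ref{zollcrit} uses only this $C^r$-bound and the smoothness of the metric. It shows that the spheres $\Sigma_y$ of $g^{(\infty)}$ form a Zoll family of mean curvature $n-1$. They are embedded and enclose $y$, being radial graphs. For the metric $g:=\eps^2g^{(\infty)}$ they have mean curvature $(n-1)/\eps=H$, and by \eqref{scales}
\[
\|g-g_0\|_{C^0}\lesssim\delta\lesssim H^{-1/3}\,.
\]
This proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{hopf}]
The theorem of G\'alvez and Mira \cite{GM} states the following. Suppose that a class of oriented surfaces in an oriented three-manifold is described by an elliptic equation over each tangent plane, and contains a smooth family whose lifts foliate the bundle of oriented tangent planes. Then every immersed sphere in the class belongs to that family.

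This applies to the surfaces of mean curvature $H$ and to the family $\{\Sigma_y\}$. If $M$ is not orientable, we first lift the family and the given sphere to the orientation cover. Multiplying $g$ by $H^2$ makes the mean curvature equal to one.
\end{proof}

\end{document}
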